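\documentclass{amsart}

\usepackage{amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\bone}{\beta_1^{(2)}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Rigid subalgebras and the first $\ell^2$-Betti number]{Rigid subalgebras of group von Neumann algebras and the first $\ell^2$-Betti number}
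\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The maximal infinite subgroups with vanishing first $\ell^2$-Betti number form a canonical almost malnormal family in any countable group $G$. We prove that every subfactor of $LG$ with property (T), and every non-amenable non-prime subfactor, intertwines into the von Neumann algebra of one of these subgroups. Nothing is assumed about $G$. We deduce a Kurosh type uniqueness theorem for groups which need not split, and we reduce the solidity of $LG$ to that of these subgroups.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group, $LG$ its von Neumann algebra and $\bone(G)$ its first $\ell^2$-Betti number. We call a subgroup of $G$ a \emph{piece} if it is maximal among the infinite subgroups with vanishing first $\ell^2$-Betti number. Such subgroups were singled out by J.\ Peterson and A.\ Thom \cite[Theorem 4.1]{PT}, who showed that they partition a torsionfree group and, under a weak form of the Atiyah Conjecture, are pairwise free. Pieces thus play for an arbitrary group the role of the indecomposable factors of a free product. This article shows that they play the same role for $LG$.

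For a free product, the position of the rigid subalgebras is described by the Kurosh type theorems of N.\ Ozawa \cite{OzKurosh}, A.\ Ioana, J.\ Peterson and S.\ Popa \cite{IPP}, J.\ Peterson \cite{Pe}, and C.\ Houdayer and Y.\ Ueda \cite{HU}: a corner of such a subalgebra can be conjugated into a free factor. The measured analogue is due to A.\ Alvarez and D.\ Gaboriau \cite{AG}. All these results start from a given splitting.

If one knows only that $\bone(G)>0$, there is still an unbounded $\ell^2$-cocycle, and hence a deformation of $LG$ which converges uniformly on rigid subalgebras. This excludes rigid \emph{regular} subalgebras \cite{Pe}, and it leads to uniqueness results for group measure space decompositions \cite{CP,Va}. But a cocycle does not come with a subgroup into which one could try to conjugate. R.\ de Santiago, B.\ Hayes, D.\ Hoff and T.\ Sinclair \cite{DHHS} showed that maximal subgroups on which a cocycle is inner give maximal rigid subalgebras. Our main result goes in the opposite direction: it produces the subgroup from the subalgebra. The symbol $\prec$ denotes intertwining in the sense of Popa.

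\begin{theorem*}[see Theorem \ref{main} and Proposition \ref{examples}]
Let $G$ be any countable group, $p\in LG$ a projection, and $Q\subset pLGp$ a diffuse von Neumann subalgebra. Let $N$ be the von Neumann algebra generated by the normalizer of $Q$. Assume that $Q$ is a factor with property (T), or that $Q'\cap pLGp$ has no amenable direct summand. Then there are central projections $z_i\in N$ with sum $p$, and pieces $H_i\subset G$, such that
$$Nz_i\prec LH_i\quad\mbox{for all } i.$$
\end{theorem*}

We use no finiteness condition, no exactness or approximation property, and no form of the Atiyah Conjecture. The theorem has content whenever $\bone(G)>0$. So it applies to the groups of \cite[Section 3]{PT}, and to the finitely generated torsion groups of D.\ Osin \cite{Os}, which fix a point in every tree.

\vspace{0.2cm}

The number $\bone(G)$ is not an invariant of $LG$, since $LF_2\cong LF_3$ \cite{OAI}. The next result shows that the pieces are invariants, provided they are rigid.

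\begin{theorem*}[see Theorem \ref{kurosh}]
Let $G$ and $G'$ be countable groups. Assume that each non-amenable piece of either group is icc, and either has property (T) or is a product of two infinite groups. Then any isomorphism $LG\to LG'$ induces a bijection $[H]\mapsto[H']$ between the conjugacy classes of non-amenable pieces, and carries $LH$ onto a unitary conjugate of $LH'$.
\end{theorem*}

Following Ozawa \cite{OzSolid}, a finite von Neumann algebra is called \emph{solid} if every diffuse subalgebra has amenable relative commutant.

\begin{theorem*}[see Theorem \ref{solid}]
Let $G$ be a countable group. Then $LG$ is solid if and only if $LH$ is solid for every piece $H\subset G$.
\end{theorem*}

\vspace{0.2cm}

Here is the plan of the paper.

Section \ref{prelim} treats pieces, the Gaussian deformation, and the notion of rigidity that we use.

In Section \ref{spectral} we attach to a rigid subalgebra an equivariant spectral measure on the Hilbert space of the cocycle. The tool is translation of the Gaussian variable. An atom of this measure gives a subgroup, namely its stabilizer, so the problem becomes to show that the measure is atomic.

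In Section \ref{networks} we choose the cocycle to be the unit current in an electrical network on the group. The maximum principle then gives an inequality which replaces the uniqueness of medians in a tree.

Section \ref{proof} contains the proof of the main theorem. The median inequality makes the action on the non-atomic part of the spectral measure amenable. The model for this step is S.\ Adams' work on trees and amenable equivalence relations \cite{Ad}. We then pass to stabilizers and repeat transfinitely, as in the proof of \cite[Theorem 4.1]{PT}. The same inequality handles the limit stages.

Section \ref{applications} contains the applications.

\section{Pieces, cocycles and rigid subalgebras}\label{prelim}

We write $1$ for the neutral element of a group, and $\lambda,\rho$ for the left and right regular representations. It is convenient to realize $LG$ as $\rho(G)''$, so that $LG=\lambda(G)'$.

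For a subgroup $H\subset G$, the basic construction of $LH\subset LG$ is the commutant of $\lambda(H)$ on $\ell^2G$. It is isomorphic to $B(\ell^2(H\backslash G))\,\bar\otimes\,LH$ and has the trace
$$\Tr_H(T)=\sum_{Hx\in H\backslash G}\langle T\delta_x,\delta_x\rangle .$$
Let $N\subset pLGp$ be a von Neumann subalgebra. By \cite[Theorem 2.1]{PoStrong} the following conditions are equivalent, and we write $N\prec LH$ if they hold.
\begin{itemize}
\item There is a non-zero projection $e\le p$ in $N'\cap\lambda(H)'$ with $\Tr_H(e)<\infty$.
\item There are a normal unital homomorphism $\theta\colon N\to qM_n(LH)q$ and a non-zero partial isometry $v\in pM_{1,n}(LG)q$ with $xv=v\theta(x)$ for all $x\in N$.
\item There is no sequence of unitaries $w_n\in N$ with $\|E_{LH}(xw_ny)\|_2\to0$ for all $x,y\in LG$.
\end{itemize}

\subsection{Pieces}

\begin{lemma}\label{pieces}
An infinite subgroup $H_0\subset G$ with $\bone(H_0)=0$ lies in a unique piece. Distinct pieces have finite intersection, and each piece is almost malnormal.
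\end{lemma}

\begin{proof}
Let $\cU G$ be the ring of operators affiliated with $LG$. By \cite[Theorem 2.2 and Remark 2.3]{PT}, a subgroup $K$ satisfies $\bone(K)=0$ if and only if every cocycle $K\to\cU G$ is inner. If $K$ is infinite, it fixes no non-zero element of $\cU G$, so the implementing element is unique.

Let $H$ be generated by all subgroups $K$ with $\bone(K)=0$ and $K\cap H_0$ infinite. A cocycle on $H$ is implemented on each such $K$ by the same element as on $H_0$, so it is inner. Hence $\bone(H)=0$, and $H$ is the unique piece containing $H_0$. If $H_0$ is itself a piece, then $H=H_0$, which gives the second claim. If $H\cap gHg^{-1}$ is infinite, then $\bone(\langle H,g\rangle)\le\bone(H)=0$ by \cite[Theorem 5.6]{PT}, so $g\in H$.
\end{proof}

\subsection{The Gaussian deformation}\label{gauss}

Let $H$ be a countable group and $K$ a separable Hilbert space. Put $\cK=K\otimes\ell^2H$ and $\cM=B(K)\,\bar\otimes\,LH$. This is the commutant of $\lambda(H)$ on $\cK$, and it has a canonical trace $\Tr$. An element $x\in\cM$ with $\|x\|_2<\infty$ has an expansion $x=\sum_g x_g\otimes\rho_g$ with $\|x\|_2^2=\sum_g\|x_g\|_{HS}^2$. Functions on $H$ act on $\cK$ by multiplication. A vector $\kappa\otimes\delta_y$ with $\|\kappa\|=1$ is called \emph{elementary}.

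An \emph{$\ell^2$-cocycle} is a map $b$ from $H$ to $\cH=\ell^2_\R(H\times\N)$ with $b(gh)=b(g)+\lambda_gb(h)$. We recall the associated deformation \cite{PS,Si} in the form we need. Let $\Omega=\R^{H\times\N}$ with the standard Gaussian measure and the shift action of $H$. Let $\widetilde\cM$ be the algebra of bounded measurable maps $T\colon\Omega\to B(\cK)$ with $T(g\omega)=\lambda_gT(\omega)\lambda_g^*$. It is isomorphic to $B(K)\,\bar\otimes\,(L^\infty(\Omega)\rtimes H)$, and it contains $\cM$ as the constant maps. The trace extends to $\widetilde\cM$, and
\begin{equation}\label{bounded}
\int_\Omega\|T(\omega)\eta\|^2\,d\omega\le\|T\|_2^2\qquad\mbox{for elementary }\eta.
\end{equation}

Let $U_t(\omega)$ be multiplication by the function $y\mapsto\exp(it\langle\omega,b(y)\rangle)$, where the series $\langle\omega,b(y)\rangle$ converges almost surely. The unitaries $U_t(g\omega)$ and $\lambda_gU_t(\omega)\lambda_g^*$ differ by a scalar. So $\alpha_t={\rm Ad}\,U_t$ is a trace preserving automorphism of $\widetilde\cM$. For $x\in\cM$ with $\|x\|_2<\infty$ we have
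\begin{align}
\|\alpha_t(x)-x\|_2^2&=2\sum_g\big(1-e^{-t^2\|b(g)\|^2/2}\big)\|x_g\|_{HS}^2,\label{def1}\\
\|\alpha_t(x)-E_\cM\alpha_t(x)\|_2^2&=\sum_g\big(1-e^{-t^2\|b(g)\|^2}\big)\|x_g\|_{HS}^2.\label{def2}
\end{align}

Let $e\in\cM$ be a projection of finite trace. A von Neumann subalgebra $Q\subset e\cM e$ is called \emph{$b$-tight} if
$$\lim_{C\to\infty}\ \sup_{x\in Q,\ \|x\|\le1}\ \sum_{\|b(g)\|>C}\|x_g\|_{HS}^2=0.$$
This is equivalent to the uniform convergence to $0$ of \eqref{def1}, or of \eqref{def2}, on the unit ball of $Q$ as $t\to0$.

\subsection{Rigid inclusions}

The following is a version of Peterson's $L^2$-rigidity \cite{Pe} which refers only to group cocycles.

\begin{definition}
An inclusion $Q\subset N$ of finite von Neumann algebras is \emph{$\ell^2$-rigid} if $\theta(Q)$ is $b$-tight for all $H,K,b,e$ as above and every normal unital homomorphism $\theta\colon N\to e\cM e$.
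\end{definition}

There are two standard sources of examples. The second one is Popa's spectral gap argument \cite{PoGap,Pe}.

\begin{propo}\label{examples}
The inclusion $Q\subset N$ is $\ell^2$-rigid if it has the relative property (T) of \cite{PoBetti}, or if $Q'\cap N$ has no amenable direct summand.
\end{propo}

\begin{proof}
Both conditions pass to normal quotients, and neither depends on the choice of a trace; see \cite[Section 4]{PoBetti} for the first. So we may assume that $N\subset e\cM e$.

In the first case, the maps $x\mapsto E_N(e\alpha_t(x)e)$ are subunital, subtracial and completely positive, and they converge pointwise to the identity of $N$. Hence they converge uniformly on the unit ball of $Q$. So $\langle\alpha_t(x),x\rangle\to\|x\|_2^2$ uniformly there, and $Q$ is $b$-tight.

In the second case put $P=Q'\cap N$. Let $x_n\in Q$ be contractions and let $t_n\to0$. The elements $X_n=e\alpha_{t_n}(x_n)e$ satisfy $\|X_n-\alpha_{t_n}(x_n)\|_2\to0$, and they commute asymptotically with $P$. The same asymptotic commutation holds for $\eta_n=X_n-E_\cM X_n$.

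The representation of $H$ on $L^2(\Omega)\ominus\C$ is contained in a multiple of the regular representation. Therefore the $\cM$-bimodule $L^2(\widetilde\cM)\ominus L^2(\cM)$ is contained in a multiple of $\cK\otimes\overline\cK$. If $\|\eta_n\|_2$ did not tend to $0$, a limit of the functionals $T\mapsto\langle(T\otimes1)\eta_n,\eta_n\rangle$ would be a non-zero positive $P$-central functional on $B(e\cK)$, dominated on $P$ by $4\Tr$. This would give an amenable direct summand of $P$. Thus $\|\eta_n\|_2\to0$, and $Q$ is $b$-tight by \eqref{def2}.
\end{proof}

\section{The spectral measure of a tight subalgebra}\label{spectral}

We keep the notation of Section \ref{gauss}. Let $T_C\subset\cH$ be the weak closure of the set $\{b(y)\mid \|b(y)\|\le C\}$. It is compact and metrizable. The union $T_b=\bigcup_C T_C$ is invariant under the affine action $g\cdot\xi=b(g)+\lambda_g\xi$.

\begin{theorem}\label{pvm}
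Let $e\in\cM$ be a projection of finite trace, and let $Q\subset e\cM e$ be diffuse and $b$-tight. There is a projection valued measure $E$ on $T_b$, acting on $\cK$, such that
\begin{enumerate}
\item[(i)] $E(T_b)=e$,
\item[(ii)] $\lambda_gE(A)\lambda_g^*=E(g\cdot A)$ for all $g\in H$ and all Borel sets $A$, and
\item[(iii)] $E$ commutes with every unitary of $e\cM e$ that normalizes $Q$.
\end{enumerate}
\end{theorem}

As $Q$ is diffuse, it contains a sequence of unitaries $(w_n)$ tending weakly to $0$. We fix such a sequence. By the Cameron--Martin theorem, translation by any $\zeta\in\cH$ preserves the measure class of $\Omega$.

\begin{lemma}\label{escape}
Let $\eta\in\cK$.
\begin{enumerate}
\item[(i)] If $\chi\in c_0(H)$, then $\chi w_n\eta\to0$.
\item[(ii)] If $T\in\widetilde\cM$, $\|T\|_2<\infty$ and $\zeta\in\cH$, then $(T(\omega+\zeta)-T(\omega))w_n\eta\to0$ in probability.
\end{enumerate}
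\end{lemma}

\begin{proof}
We may assume that $\eta$ is elementary.

(i) Let $k\in B(K)$ be a projection of finite rank. By \eqref{bounded},
$$\|((1-k)\otimes1)w_n\eta\|\le\|((1-k)\otimes1)e\|_2,$$
and the right side is small for large $k$. The operator $k\otimes\chi$ is compact, so $(k\otimes\chi)w_n\eta\to0$.

(ii) If $\|T\|_2$ is small, then $T(\omega)w_n\eta$ is small in probability, uniformly in $n$, by \eqref{bounded}. By equivalence of measures, so is $T(\omega+\zeta)w_n\eta$. By density and linearity we may therefore assume that
$$T(\omega)(\kappa\otimes\delta_y)=a(y^{-1}\omega)\,k\kappa\otimes\delta_{yg^{-1}},$$
where $k$ has finite rank and $a$ is a bounded Lipschitz function of finitely many coordinates. As $y\to\infty$, the vectors $y^{-1}\zeta$ tend weakly to $0$. So $|a(y^{-1}\omega+y^{-1}\zeta)-a(y^{-1}\omega)|$ is bounded by a $c_0$-function of $y$ which does not depend on $\omega$. Now apply (i).
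\end{proof}

\begin{proof}[Proof of Theorem \ref{pvm}]
\emph{Step 1: an intertwiner.} Put $\eps_t=\sup\|\alpha_t(w)-w\|_2$, where $w$ runs over the unitaries of $Q$. Then $\eps_t\to0$ as $t\to0$. For $t>0$, let $v_t$ be the element of minimal $2$-norm in the closed convex hull of the elements $\alpha_t(w)w^*$. It is a contraction in $\alpha_t(e)\widetilde\cM e$, with $\|v_t-e\|_2\le\eps_t$ and $\alpha_t(w)v_t=v_tw$ for all $w\in Q$. Hence
$$Y_t(\omega)=v_t(\omega)^*U_t(\omega)$$
is an operator on $e\cK$ which almost surely commutes with $Q$.

The element $q_t=Y_t^*Y_t=\alpha_{-t}(v_tv_t^*)$ lies in $e\widetilde\cM e$ and commutes with $Q$. For $\eta,\eta'\in e\cK$ and $\zeta\in\cH$ we thus have
$$\langle(q_t(\omega+\zeta)-q_t(\omega))\eta,\eta'\rangle=\langle(q_t(\omega+\zeta)-q_t(\omega))w_n\eta,w_n\eta'\rangle,$$
and the right side tends to $0$ in probability by Lemma \ref{escape}. So $q_t$ is invariant under all translations from $\cH$. By the zero-one law, it does not depend on $\omega$. Moreover $\|q_t-e\|_2\le3\eps_t$, so $q_t\to e$ strongly as $t\to0$.

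\emph{Step 2: boundary values.} Fix $\zeta\in\cH$ and put $F_\zeta(y)=\exp(i\langle\zeta,b(y)\rangle)$. With $\omega'=\omega+\zeta/t$ we have $U_t(\omega')=U_t(\omega)F_\zeta$. Therefore, for $\eta,\eta'\in e\cK$,
\begin{align*}
\langle Y_t(\omega)w_n^*F_\zeta w_n\eta,\eta'\rangle&=\langle U_t(\omega)F_\zeta w_n\eta,\ v_t(\omega)w_n\eta'\rangle,\\
\langle Y_t(\omega')\eta,\eta'\rangle&=\langle U_t(\omega)F_\zeta w_n\eta,\ v_t(\omega')w_n\eta'\rangle.
\end{align*}
The difference tends to $0$ in probability, by Lemma \ref{escape}. So every weak limit point $Z$ of $w_n^*F_\zeta w_n$ satisfies
$$Y_t(\omega)Z=Y_t(\omega+\zeta/t)\qquad\mbox{almost surely, for each }t>0.$$
This has two consequences. First, $q_tZ$ is determined by $t$ and $\zeta$. Letting $t\to0$, we see that $w_n^*F_\zeta w_n$ converges weakly to an operator $Z_\zeta$ which does not depend on the sequence $(w_n)$. Second, $Z_\zeta^*q_tZ_\zeta=q_t$, since $q_t$ is constant. Letting $t\to0$ gives $Z_\zeta^*Z_\zeta=e$. Expanding the square, we obtain
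\begin{equation}\label{strong}
\|F_\zeta w_n\eta-w_nZ_\zeta\eta\|\to0\qquad\mbox{for all }\eta\in e\cK.
\end{equation}

\emph{Step 3: the normalizer.} Let $u$ normalize $Q$, and let $\eta,\eta'$ be elementary. Using the sequence $uw_nu^*$, we get
$$\langle Z_\zeta u\eta,u\eta'\rangle=\lim_n\langle F_\zeta uw_n\eta,uw_n\eta'\rangle.$$
Let $u_0$ be a finite sum of operators $k\otimes\rho_g$ with $k$ of finite rank. The function $y\mapsto F_\zeta(yg^{-1})-F_\zeta(y)$ lies in $c_0(H)$, because $b(yg^{-1})-b(y)=\lambda_yb(g^{-1})$ tends weakly to $0$. So Lemma \ref{escape} gives
$$\langle F_\zeta u_0w_n\eta,uw_n\eta'\rangle-\langle F_\zeta w_n\eta,u_0^*uw_n\eta'\rangle\to0.$$
By \eqref{bounded}, replacing $u_0$ by $u$ changes each term by at most $\|u-u_0\|_2$, which can be made arbitrarily small. Hence $u^*Z_\zeta u=Z_\zeta$.

\emph{Step 4: the measure.} Let $\zeta$ run over a countable, dense, $H$-invariant $\mathbb Q$-linear subspace of $\cH$. The functions $F_\zeta$ generate a separable $H$-invariant $C^*$-algebra $C(X)\subset\ell^\infty(H)$. By \eqref{strong}, the formula $\Phi(F)=\lim_n w_n^*Fw_n$ defines a $*$-homomorphism $C(X)\to B(e\cK)$. It is equivariant because $\lambda(H)$ commutes with the $w_n$, and its range commutes with the normalizer by Step 3. Let $E$ be its spectral measure.

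There is an equivariant injection $T_b\to X$, under which $F_\zeta$ takes the value $\exp(i\langle\zeta,\xi\rangle)$ at $\xi$. It is continuous on $T_C$, and it identifies $T_C$ with the closure in $X$ of the set $B_C=\{y\mid\|b(y)\|\le C\}$. Consider functions $F\in C(X)$ with $1_{T_C}\le F\le1$, and take the infimum over them. For elementary $\eta=\kappa\otimes\delta_y$ this gives
$$\langle E(T_C)\eta,\eta\rangle\ge\liminf_n\|1_{B_C}w_n\eta\|^2\ge\|e\eta\|^2-\sup_n\sum_{\|b(g)\|>C-\|b(y)\|}\|(w_n)_g\|_{HS}^2.$$
By tightness, the last term tends to $0$ as $C\to\infty$. Thus $E(T_b)=e$.
\end{proof}

\section{Electrical networks}\label{networks}

\subsection{The resistance cocycle}

Let $H$ be a countable group, and choose weights $c(g)>0$ for $g\ne1$. For each $x\in H$ and $g\neq1$, join $x$ to $xg$ by a copy of the interval $[0,1]$. The group acts freely on these oriented edges by left translation. Let $\cD$ be the space of real functions on the resulting metric graph which are absolutely continuous on each edge and have finite energy
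$$\cE(f)=\cE(f,f),\qquad\cE(f,k)=\sum_{x,g}c(g)\int_{(x,g)}f'k'.$$
We refer to \cite{LP} for background on networks. We use intervals, and not only vertices, in order to have the chain rule. In particular, $\cD$ is closed under $\wedge$ and $\vee$, and
\begin{equation}\label{local}
\cE(f\wedge\eps)=\cE(f,f\wedge\eps)\qquad\mbox{for every constant }\eps.
\end{equation}

The derivative embeds the Hilbert space $\cD/\R$ equivariantly into a multiple of the real regular representation. Define $r(x)\in\cD/\R$ by
$$\cE(r(x),f)=f(x)-f(1)\qquad\mbox{for all } f\in\cD.$$
Then $r$ is an $\ell^2$-cocycle, the \emph{resistance cocycle}.

\begin{lemma}\label{unbounded}
If $\bone(H)>0$, the weights can be chosen so that $r$ is unbounded. Then $H$ has no fixed point in $T_r$.
\end{lemma}

\begin{proof}
By the proof of \cite[Theorem 2.2]{PT}, the map $H^1(H,LH)\to H^1(H,\cU H)$ is a dimension isomorphism. So there is a cocycle with values in $LH\subset\ell^2H$ which is not inner in $\cU H$. It is then unbounded in $\ell^2H$. Taking its real or imaginary part, we get an unbounded cocycle $a\colon H\to\ell^2_\R H$ such that each operator $\delta_x\mapsto\lambda_xa(g)$ has a finite norm $m(g)$.

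Choose the weights so that $\sum_gc(g)m(g)^2\le1$. For $\zeta\in\ell^2_\R H$, extend $f(x)=\langle\zeta,a(x)\rangle$ linearly to the edges. Then
$$\cE(f)=\sum_gc(g)\sum_x\langle\zeta,\lambda_xa(g)\rangle^2\le\|\zeta\|^2.$$
Hence $\|a(x)\|\le\|r(x)\|$ for all $x$, and $r$ is unbounded. An affine isometric action with an unbounded orbit has no fixed point.
\end{proof}

\subsection{A median inequality}

For $\xi\in T_r$ and $f\in\cD$, put $f(\xi)=f(1)+\cE(\xi,f)$. If $r(x_n)\to\xi$ weakly, then $f(\xi)=\lim f(x_n)$. So evaluation at $\xi$ is positive and commutes with $\wedge$ and $\vee$. We regard a vertex $y$ as the point $r(y)\in T_r$.

For $y,\eta\in T_r$, let $u_y^\eta\in\cD$ be the function with
$$u_y^\eta(\eta)=0,\qquad\cE(u_y^\eta,f)=f(y)-f(\eta)\quad\mbox{for all }f\in\cD.$$
Then $u_y^\eta(\xi)=\cE(u^\eta_\xi,u^\eta_y)=u_\xi^\eta(y)$. The number $R(\xi,\eta)=u_\xi^\eta(\xi)=\|\xi-\eta\|^2$ is positive for $\xi\ne\eta$. In that case we put
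$$h_{\xi,\eta}=u_\xi^\eta/R(\xi,\eta).$$
The function $u_\xi^\eta+u_\eta^\xi$ has zero energy. Evaluating it at $\eta$ gives $h_{\xi,\eta}+h_{\eta,\xi}=1$.

Let $\cP_\eta$ be the cone of those $u\in\cD$ with $u(\eta)=0$ for which $\cE(u,f)\ge0$ whenever $f\ge0$ and $f(\eta)=0$. It contains every $u_y^\eta$.

\begin{lemma}\label{potential}
\begin{enumerate}
\item[(i)] If $u\in\cP_\eta$, then $u\ge0$, and $u\wedge\eps\in\cP_\eta$ for all $\eps>0$.
\item[(ii)] If $\xi\ne\eta$, then $0\le h_{\xi,\eta}\le1$ and $u_y^\eta\ge h_{\xi,\eta}(y)\,u_\xi^\eta$ for all $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The negative part of $u$ satisfies $0\le\cE(u,u_-)=-\cE(u_-)$. So it is constant, and it vanishes at $\eta$. Now let $f\ge0$ with $f(\eta)=0$, and let $s>0$. Test $u$ against $f\wedge s(\eps-u)_+$. With all integrals weighted by $c$, we get
$$0\le\int_{\{f\le s(\eps-u)_+\}}u'f'\ -\ s\int_{\{f>s(\eps-u)_+,\ u<\eps\}}(u')^2 .$$
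So the first integral is non-negative. As $s\to\infty$, its domain increases to $\{u<\eps\}\cup\{f=0\}$. Since $f'=0$ almost everywhere on $\{f=0\}$, it converges to $\cE(u\wedge\eps,f)$.

(ii) Both $h_{\xi,\eta}$ and $h_{\eta,\xi}$ are non-negative by (i). The function $k=u_y^\eta-h_{\xi,\eta}(y)u_\xi^\eta$ vanishes at $\eta$ and at $\xi$, and hence so does $k_-$. Thus $-\cE(k_-)=\cE(k,k_-)=k_-(y)\ge0$, and $k_-=0$.
\end{proof}

For $\eta\in T_r$ and $\eps>0$ we now define a Markov kernel $\Pi_\eta^\eps$ on $H$. Given $y\in H$, assign to $x\in H$ the mass
$$\frac1\eps\sum_gc(g)\int_{(x,g)}\big((u_y^\eta\wedge\eps)'\big)^2 .$$
By \eqref{local}, the total mass is $\eps^{-1}\min(u^\eta_y(y),\eps)\le1$. We put the missing mass at $y$, and call the resulting probability measure $\delta_y\Pi_\eta^\eps$. Informally, it records from which side the current that starts at $y$ arrives at $\eta$. The kernel is Borel in $\eta$, and $\delta_{gy}\Pi_{g\cdot\eta}^\eps=g(\delta_y\Pi_\eta^\eps)$.

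The \emph{affinity} of two probability measures on a countable set is
$$A(\mu,\mu')=\sum_x\sqrt{\mu(x)\mu'(x)}.$$
By the Cauchy--Schwarz inequality, it is jointly concave, and it does not decrease when a Markov kernel is applied to both measures. We write $h(\mu)=\sum_y h(y)\mu(y)$.

\begin{propo}\label{median}
Let $\xi\ne\eta$ be points of $T_r$ and put $h=h_{\xi,\eta}$. For all $\mu,\mu'\in\Prob(H)$,
$$A(\mu\Pi_\eta^\eps,\ \mu'\Pi_\eta^\eps)\ \ge\ h(\mu)h(\mu')-\frac{\eps}{R(\xi,\eta)}.$$
\end{propo}

\begin{proof}
By concavity we may assume that $\mu=\delta_y$ and $\mu'=\delta_{y'}$. Write $R=R(\xi,\eta)$ and $m=\min(h(y),h(y'))$, and put
$$a=u_y^\eta\wedge\eps,\qquad a'=u_{y'}^\eta\wedge\eps,\qquad k=(m\,u_\xi^\eta)\wedge\eps.$$
By the Cauchy--Schwarz inequality, the affinity is at least $\cE(a,a')/\eps$. By Lemma \ref{potential}, the functions $a,a',k$ lie in $\cP_\eta$, and $k\le a$ and $k\le a'$. Using the definition of $\cP_\eta$ twice, and then \eqref{local}, we find
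$$\cE(a,a')\ge\cE(k,a')\ge\cE(k,k)=\cE(m\,u_\xi^\eta,k)=m\,k(\xi)=m\min(mR,\eps).$$
The right side is at least $\eps(m-\eps/R)$, and $m\ge h(y)h(y')$.
\end{proof}

When $\xi$ and $\eta$ are exchanged, $h$ is replaced by $1-h$. So the currents from the points of a given set cannot arrive from mutually different sides both at $\xi$ and at $\eta$. This is the sense in which medians are unique.

\section{The position of rigid subalgebras}\label{proof}

\subsection{Two lemmas on amenability}

Let $X$ be a standard Borel $G$-space with a quasi-invariant probability measure $\nu$. A \emph{Reiter sequence} is a sequence of Borel maps $z_k$ from $X$ to the unit sphere of $\ell^2_\R G$ such that $\|z_k(g\eta)-\lambda_gz_k(\eta)\|\to0$ in measure, for every $g\in G$.

\begin{lemma}\label{reiter}
Assume that $\nu$ has no atoms. Let $\zeta^n$ be Borel maps from $X\times G$ to the unit sphere of $\ell^2_\R G$ with $\zeta^n(g\eta,gx)=\lambda_g\zeta^n(\eta,x)$. Write $\zeta^n(\eta,\mu)=\sum_x\mu(x)\zeta^n(\eta,x)$. Suppose that
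\begin{equation}\label{half}
\liminf_n\ \max\big(\|\zeta^n(\eta,\mu)\|,\|\zeta^n(\eta',\mu)\|\big)\ge\frac12
\end{equation}
for all $\eta\ne\eta'$ and all finitely supported $\mu\in\Prob(G)$. Then there is a Reiter sequence.
\end{lemma}

\begin{proof}
Fix $\mu$ and put $B_n=\{\eta\mid\|\zeta^n(\eta,\mu)\|<1/3\}$. By \eqref{half}, a pair of distinct points lies in $B_n\times B_n$ for only finitely many $n$. The diagonal is a null set, so $\nu(B_n)\to0$.

For a finite non-empty set $F\subset G$, let $z_F^n(\eta)$ be the vector of minimal norm in the convex hull of $\{\zeta^n(\eta,x)\mid x\in F\}$. Applying the previous paragraph to a finite $1/12$-net in $\Prob(F)$ for the $\ell^1$-norm, we get
\begin{equation}\label{quarter}
\nu\{\eta\mid\|z_F^n(\eta)\|<1/4\}\to0\qquad(n\to\infty).
\end{equation}
We also have $z_{gF}^n(g\eta)=\lambda_gz_F^n(\eta)$, and
$$\|z_{F_0}^n-z_F^n\|^2\le\|z_{F_0}^n\|^2-\|z_F^n\|^2\qquad\mbox{for }F_0\subset F.$$

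Fix a free ultrafilter on $\N$, and let $a(F)$ be the limit of $\int\|z_F^n\|^2d\nu$ along it. Given $\delta>0$, choose $F_0$ with $a(F_0)<\inf_Fa(F)+\delta^2$. Given a finite set $S\subset G$ containing $1$, put $F=S^{-1}F_0$. Then $F_0\subset gF$ for all $g\in S$. So there are arbitrarily large $n$ for which all the maps $z_{gF}^n$, $g\in S$, are within $\delta$ of $z_{F_0}^n$ in $L^2(\nu)$. Now
$$z_F^n(g\eta)-\lambda_gz_F^n(\eta)=(z_F^n-z_{gF}^n)(g\eta).$$
Since $\nu$ is quasi-invariant, this is as small in measure as we like, for all $g\in S$, once $\delta$ is small enough. By \eqref{quarter} we can normalize these vectors, and we obtain a Reiter sequence.
\end{proof}

The next lemma is the usual way to use an amenable action; compare \cite[Chapters 4 and 15]{BO}.

\begin{lemma}\label{injective}
Let $N\subset pLGp$ be a von Neumann subalgebra. Let $E$ be a projection valued measure on $X$, acting on $p\ell^2G$ and commuting with $N$, with the same null sets as $\nu$, and with $\lambda_gE(A)\lambda_g^*=E(gA)$. Put $p_0=E(X)$. If there is a Reiter sequence, then $Np_0$ is amenable.
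\end{lemma}

\begin{proof}
The projection $p_0$ commutes with $\lambda(G)$, so $p_0\in N'\cap pLGp$. Put $Z_k(g)=\int z_k(\eta)(g)\,dE(\eta)$. Then $\sum_gZ_k(g)^2=p_0$, and
$$\Psi_k(T)=\sum_gZ_k(g)\,\lambda_gT\lambda_g^*\,Z_k(g)$$
is a unital completely positive map on $B(p_0\ell^2G)$ which fixes $Np_0$ pointwise.

The operator $\lambda_s\Psi_k(T)\lambda_s^*$ is given by the same formula, with $z_k(\eta)$ replaced by $\lambda_sz_k(s^{-1}\eta)$. Hence, for a unit vector $\xi\in p_0\ell^2G$,
$$\big|\langle(\lambda_s\Psi_k(T)\lambda_s^*-\Psi_k(T))\xi,\xi\rangle\big|\le2\|T\|\Big(\int\|\lambda_sz_k(s^{-1}\eta)-z_k(\eta)\|^2\,d\langle E(\eta)\xi,\xi\rangle\Big)^{1/2},$$
which tends to $0$. So a point-weak limit point of the $\Psi_k$ takes values in $p_0LGp_0$. Composing it with the conditional expectation onto $Np_0$ gives a conditional expectation from $B(p_0\ell^2G)$ onto $Np_0$.
\end{proof}

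\subsection{The main theorem}

\begin{theorem}\label{main}
Let $G$ be a countable group, $p\in LG$ a projection, and $Q\subset pLGp$ a diffuse von Neumann subalgebra. Let $N$ be generated by the normalizer of $Q$ in $pLGp$, and assume that $Q\subset N$ is $\ell^2$-rigid. Then there are central projections $z_0,z_1,\dots$ of $N$ with sum $p$, and pieces $H_1,H_2,\dots$ of $G$, such that
\begin{enumerate}
\item[(i)] $Nz_0$ is amenable, and
\item[(ii)] $Nz\prec LH_i$ for every $i\ge1$ and every non-zero central projection $z\le z_i$.
\end{enumerate}
\end{theorem}

\begin{proof}
Note that $N'\cap pLGp$ is the center of $N$, since $N$ contains $Q'\cap pLGp$. Let $z_0$ be the largest central projection for which $Nz_0$ is amenable. Put $p_1=p-z_0$, and assume $p_1\ne0$.

A \emph{frame} is a countable $G$-set $V$ together with non-zero projections $e_v\in B(\ell^2G)$, $v\in V$, which commute with $N$ and satisfy
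$$\sum_{v\in V}e_v=p_1,\qquad\lambda_ge_v\lambda_g^*=e_{gv}.$$
If $G_v$ denotes the stabilizer of $v$, then $e_v\in\lambda(G_v)'$ and
\begin{equation}\label{finite}
\Tr_{G_v}(e_v)=\sum_{G_vx\in G_v\backslash G}\langle e_{x^{-1}v}\delta_1,\delta_1\rangle\le1.
\end{equation}
We will find a frame in which all stabilizers have vanishing first $\ell^2$-Betti number.

\vspace{0.1cm}
\emph{Step 1: the recursion.} We construct frames $V_\alpha$ for countable ordinals $\alpha$, with compatible equivariant maps $V_\alpha\to V_\beta$ for $\beta<\alpha$. Each $e_v$, $v\in V_\beta$, will be the sum of the projections over its preimage. Let $V_0$ be a point, with the projection $p_1$. For $\alpha>0$ we first define a standard Borel $G$-space $X_\alpha$, with compatible maps to all earlier $V_\beta$. It carries an equivariant projection valued measure $E_\alpha$ which commutes with $N$ and has total mass $p_1$.

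Suppose that $\alpha=\beta+1$. Choose one point $v$ in each orbit of $V_\beta$. If $\bone(G_v)=0$, let $T_v$ be a point, carrying the projection $e_v$. If $\bone(G_v)>0$, choose a network on $G_v$ as in Lemma \ref{unbounded}, with resistance cocycle $r$, and put $T_v=T_r$. By \eqref{finite}, the map $x\mapsto xe_v$ is a normal homomorphism from $N$ into a corner of finite trace of
$$\lambda(G_v)'\cong B(\ell^2(G_v\backslash G))\,\bar\otimes\,LG_v.$$
The algebra $Qe_v$ is diffuse, and it is $r$-tight by $\ell^2$-rigidity. So Theorem \ref{pvm} gives a $G_v$-equivariant projection valued measure on $T_v$, which commutes with $N$ and has total mass $e_v$.

Now translate by $G$. Every $v\in V_\beta$ receives a space $T_v$. If $\bone(G_v)>0$, it also receives a network on a coset $C_v\subset G$, with $C_{gv}=gC_v$. Put $X_\alpha=\bigsqcup_vT_v$, and let $E_\alpha$ be the sum of the measures.

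If $\alpha$ is a limit ordinal, let $X_\alpha$ be the inverse limit of the $V_\beta$, $\beta<\alpha$. Let $E_\alpha$ be the projection valued measure whose marginals are the given frames.

In both cases, Step 2 will show that $E_\alpha$ is purely atomic. We then let $V_\alpha\subset X_\alpha$ be its set of atoms.

\vspace{0.1cm}
\emph{Step 2: $E_\alpha$ is atomic.} Write $\eta_\beta$ for the image of $\eta\in X_\alpha$ at level $\beta\le\alpha$. For $\beta<\alpha$, the point $\eta_{\beta+1}$ lies in $T_v$, where $v=\eta_\beta$.

Fix a proper left invariant metric on $G$. Let $D_v$ be the Markov kernel which sends $x\in G$ to the uniform measure on the nearest points of $C_v$. We define a Markov kernel on $G$ by
$$K_{\eta,\beta}^\eps=D_v\,\Pi_{\eta_{\beta+1}}^\eps\qquad(v=\eta_\beta)$$
if $\bone(G_v)>0$, and we let $K_{\eta,\beta}^\eps$ be the identity otherwise. Kernels act on measures from the right, so $D_v$ is applied first. Note that $K_{\eta,\beta}^\eps$ depends on $\eta$ only through $\eta_{\beta+1}$.

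Write $\{\beta\mid\beta<\alpha\}$ as an increasing union of finite sets $I_n$. If $I_n=\{\beta_1<\dots<\beta_k\}$, put
$$L_\eta^n=K_{\eta,\beta_1}^{1/n}\cdots K_{\eta,\beta_k}^{1/n},\qquad\zeta^n(\eta,x)=\sqrt{\delta_xL_\eta^n}\ \in\ell^2_\R G.$$
These maps are Borel and equivariant. We check condition \eqref{half}.

Let $\eta\ne\eta'$. The first level at which they differ is not a limit ordinal, since a point at a limit level is determined by its earlier images. So there is $\beta<\alpha$ such that $\eta_\beta=\eta'_\beta=v$, while $\xi=\eta_{\beta+1}$ and $\xi'=\eta'_{\beta+1}$ are distinct points of $T_v$. In particular $\bone(G_v)>0$.

Let $n$ be so large that $\beta\in I_n$. The factors with $\beta_j<\beta$ are the same in $L_\eta^n$ and in $L_{\eta'}^n$. Let $m_x\in\Prob(C_v)$ be the result of applying these factors, and then $D_v$, to $\delta_x$. The factors with $\beta_j>\beta$ can only increase affinities. So Proposition \ref{median}, with $h=h_{\xi',\xi}$, gives
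$$\langle\zeta^n(\eta,x),\zeta^n(\eta,y)\rangle\ge A\big(m_x\Pi_\xi^{1/n},m_y\Pi_\xi^{1/n}\big)\ge h(m_x)h(m_y)-\frac1{nR(\xi,\xi')}.$$
The same holds for $\eta'$, with $1-h$ in place of $h$. Given $\mu$, put $s=\sum_x\mu(x)h(m_x)\in[0,1]$. Then
$$\|\zeta^n(\eta,\mu)\|^2\ge s^2-\frac1{nR(\xi,\xi')},\qquad\|\zeta^n(\eta',\mu)\|^2\ge(1-s)^2-\frac1{nR(\xi,\xi')}.$$
One of $s$ and $1-s$ is at least $1/2$, so \eqref{half} holds.

The set of atoms of $E_\alpha$ is countable and invariant. Suppose that the restriction $E$ of $E_\alpha$ to its complement is not zero. Choose a probability measure $\nu$ with the same null sets as $E$. It is quasi-invariant and has no atoms. By Lemmas \ref{reiter} and \ref{injective}, the algebra $Np_0$ is amenable, where $p_0=E(X_\alpha)$. But $p_0\le p_1$ is a non-zero central projection of $N$. This contradicts the choice of $z_0$.

\vspace{0.1cm}
\emph{Step 3: the recursion stops.} Fix a faithful normal state $\varphi$ on $B(\ell^2G)$. The numbers $s_\alpha=\sum_{v\in V_\alpha}\varphi(e_v)^2$ are non-increasing in $\alpha$. Suppose that $\bone(G_v)>0$ for some $v\in V_\alpha$. By Lemma \ref{unbounded}, the group $G_v$ permutes the atoms in $T_v$ without a fixed point. So there are at least two of them, and $s_{\alpha+1}<s_\alpha$. A strictly decreasing well-ordered family of real numbers is countable. Hence there is a countable $\alpha$ such that $\bone(G_v)=0$ for all $v\in V_\alpha$.

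\vspace{0.1cm}
\emph{Step 4: conclusion.} Let $O_1,O_2,\dots$ be the orbits in this $V_\alpha$, and put $z_i=\sum_{v\in O_i}e_v$. These projections commute with $\lambda(G)$ and with $N$, so they are central in $N$. Their sum is $p_1$.

Fix $v\in O_i$. If $G_v$ were finite, then $e_v$ would have finite rank by \eqref{finite}. This is impossible, because $Qe_v$ is diffuse. So $G_v$ lies in a piece $H_i$, by Lemma \ref{pieces}. Let $z\le z_i$ be a non-zero central projection of $N$. Then $ze_v\ne0$, since $z$ commutes with $\lambda(G)$. The projection $ze_v$ lies in $N'\cap\lambda(G_v)'$ and has finite trace. Therefore $Nz\prec LG_v$, and hence $Nz\prec LH_i$.
\end{proof}

The first theorem of the introduction follows from Proposition \ref{examples}. In both of its cases $N$ contains a unital subalgebra without amenable summand, so $z_0=0$. A non-amenable non-prime subfactor $P_1\,\bar\otimes\,P_2$, with $P_1$ non-amenable and $P_2$ diffuse, is covered by taking $Q=P_2$.

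\section{Applications}\label{applications}

\subsection{Uniqueness of the pieces}

Call a ${\rm II}_1$ factor $P$ \emph{$\ell^2$-rigid} if it has a diffuse regular subalgebra $Q$ such that $Q\subset P$ is $\ell^2$-rigid. Let $H$ be an icc group. By Proposition \ref{examples}, the factor $LH$ is $\ell^2$-rigid if $H$ has an infinite normal subgroup which has the relative property (T) or a non-amenable centralizer. This includes property (T) groups and non-amenable products of two infinite groups.

We use the following standard consequence of mixing; see \cite[Theorem 3.1]{PoStrong} for the argument. Let $H\subset G$ be almost malnormal and let $B\subset qM_n(LH)q$ be diffuse. Then every $x\in qM_n(LG)$ with $Bx\subset xM_n(LH)$ belongs to $M_n(LH)$. In particular, the normalizer and the relative commutant of $B$ in $qM_n(LG)q$ lie in $M_n(LH)$.

\begin{theorem}\label{kurosh}
Let $G$ and $G'$ be countable groups. Assume that $LH$ is an $\ell^2$-rigid factor for each non-amenable piece $H$ of either group. Let $\phi\colon LG\to LG'$ be an isomorphism. Then there is a bijection $[H]\mapsto[H']$ between the conjugacy classes of non-amenable pieces of $G$ and of $G'$, such that $\phi(LH)$ is unitarily conjugate to $LH'$.
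\end{theorem}

\begin{proof}
Identify $LG$ and $LG'$ with one algebra $M$. Let $H$ be a non-amenable piece of $G$, and let $Q\subset LH$ be a diffuse regular subalgebra with $Q\subset LH$ $\ell^2$-rigid. By Lemma \ref{pieces} and mixing, the normalizer of $Q$ in $M$ generates $LH$, and $(LH)'\cap M=\C$. In particular $M$ is a factor, so the two group traces agree.

Theorem \ref{main}, applied to $G'$, gives a piece $H'$ with $LH\prec LH'$. Choose $\theta\colon LH\to qM_n(LH')q$ and $v$ as in Section \ref{prelim}. The group $H'$ is non-amenable, so $LH'$ is a factor. The projection $vv^*$ commutes with $LH$, hence $vv^*=1$. The projection $v^*v$ commutes with $\theta(LH)$, hence it lies in $M_n(LH')$. It has the trace of $e_{11}\otimes1$, so it is equivalent to $e_{11}\otimes 1$ in $M_n(LH')$. This gives a unitary $u\in M$ with $u^*LHu\subset LH'$.

By symmetry, there are a piece $H_1$ of $G$ and a unitary $u'\in M$ with $u'^*LH'u'\subset LH_1$. Then $LH\prec LH_1$. It follows that $H\cap gH_1g^{-1}$ is infinite for some $g\in G$, for otherwise any sequence of distinct elements of $H$ would violate the third condition in Section \ref{prelim}. By Lemma \ref{pieces} we have $H=gH_1g^{-1}$. After changing $u'$, we may assume that $H_1=H$.

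Now $(uu')^*LH(uu')\subset LH$, so $uu'\in LH$ by mixing. Hence both inclusions are equalities, and $u^*LHu=LH'$. The argument of the previous paragraph also shows that pieces of one group with unitarily conjugate algebras are conjugate. So $[H]\mapsto[H']$ is well defined and injective, and it is surjective by symmetry.
\end{proof}

\subsection{Solidity}

\begin{theorem}\label{solid}
Let $G$ be a countable group. Then $LG$ is solid if and only if $LH$ is solid for every piece $H\subset G$.
\end{theorem}

\begin{proof}
Solidity passes to subalgebras, which gives one direction. Suppose that $LG$ is not solid. Then there are a non-zero projection $p$ and commuting subalgebras $Q,P\subset pLGp$, such that $Q$ is diffuse and $P$ has no amenable summand. By Proposition \ref{examples} and Theorem \ref{main}, there are a piece $H$ and a normal unital homomorphism
$$\theta\colon Q\vee P\to qM_n(LH)q,\qquad q\ne0.$$
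The algebra $\theta(P)$ is of type ${\rm II}_1$, so it contains a unital copy of $M_n(\C)$. Let $a$ be a minimal projection of this copy. Comparing center valued traces, we see that $a$ is equivalent in $M_n(LH)$ to a projection $r\in LH$. So $rLHr$ contains commuting copies of the diffuse algebra $\theta(Q)a$ and the non-amenable algebra $a\theta(P)a$. Adding $(1-r)LH(1-r)$ to the first, we obtain a diffuse subalgebra of $LH$ with non-amenable relative commutant.
\end{proof}

Peterson \cite{Pe} proved that $LG$ has no diffuse $L^2$-rigid subalgebra if $G$ has a proper $\ell^2$-cocycle. The next corollary replaces properness by a condition on the subgroups of $G$ alone.

\begin{coro}
Assume that every non-amenable subgroup of $G$ has a positive first $\ell^2$-Betti number. Then $LG$ is solid, and no corner of $LG$ contains a ${\rm II}_1$ factor with property (T).
\end{coro}

\begin{proof}
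All pieces are amenable, so Theorems \ref{solid} and \ref{main} apply.
\end{proof}

\begin{remark}
Our method locates only non-amenable algebras which are rigid. It does not settle the question, suggested by the closing remarks of \cite{PT}, whether diffuse amenable subalgebras of $LG$ have unique maximal amenable extensions whenever $G$ has a proper $\ell^2$-cocycle. For free groups this is known by work of B.\ Hayes \cite{Ha}, combined with \cite{BeC} or \cite{BoC}.
\end{remark}

\end{document}
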